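# Murphy's law for Hilbert functions of complete intersection curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that the Hilbert function of a one-dimensional local complete intersection is nondecreasing. In fact, every finite sequence of integers occurs as a block of consecutive differences of the Hilbert function of a reduced complete intersection curve of embedding dimension four. This embedding dimension is the smallest possible. We also construct complete intersection branches in four-space whose Hilbert functions decrease at almost every step before stabilizing, and six-generated complete intersection numerical semigroups with decreasing Hilbert function.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a local ring of dimension $d$, with associated graded ring $G$. Write
$$H_R(m)=\dim_k\mathfrak m^m/\mathfrak m^{m+1},\qquad \Delta H_R(m)=H_R(m)-H_R(m-1).$$
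The Hilbert series is $HS_R(T)=\sum_m H_R(m)T^m=h_R(T)/(1-T)^d$.

De Stefani, Rossi and Varbaro [DRV] study which properties of $R$ constrain $G$. They show that connectedness passes from a complete local ring to $G$, and deduce bounds on the multiplicity and on the second coefficient of $h_R$. A central problem of this kind concerns complete intersections.

**Conjecture.** *The Hilbert function of a one-dimensional local complete intersection is nondecreasing.*

This is recorded as a long-standing conjecture in [P2]. It is the complete intersection case of Rossi's problem for Gorenstein rings [R, Problem 4.9].

### Previous results

- Elias [E] proved monotonicity for equicharacteristic one-dimensional Cohen–Macaulay rings of embedding dimension at most three. Puthenpurakal [P1] proved it for complete intersections of positive dimension and codimension two.
- The conjecture holds for many families of monomial curves [AM, AMS].
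- Cohen–Macaulay rings with decreasing Hilbert function were found by Herzog and Waldi [HW], by Orecchia [O] in every embedding dimension at least five, and by Gupta and Roberts [GR] in embedding dimension four.
- Oneto, Strazzanti and Tamone [OST] found Gorenstein examples, which left the complete intersection case open.
- For numerical semigroup rings, even without a Gorenstein hypothesis, monotonicity was open in embedding dimensions four through nine [DDM, S].

### New results

**Theorem A.** *Let $k$ be an infinite field and let $c_1,\dots,c_\ell$ be arbitrary integers. There are a reduced, weighted homogeneous, one-dimensional complete intersection $R=k[[s,v,y,z]]/(f_1,f_2,f_3)$ and an integer $m\ge0$ such that*
$$\Delta H_R(m+t)=c_t\qquad(1\le t\le \ell).$$

By Elias's theorem, four variables cannot be replaced by three. Here is an explicit counterexample to the conjecture:
$$R=\mathbb Q[[s,v,y,z]]\Big/\Big(\prod_{i=1}^{28}(v-is^2),\ \ y^{28}-s^{24}v^2,\ \ z^{28}-v^{14}\Big).\tag{1}$$
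We show in Section 3 that $H_R(m)=21950-m$ for $167\le m\le194$.

The conjecture also fails for domains.

**Theorem B.** *Let $\operatorname{char}k=0$ and $\varepsilon>0$. There are a one-dimensional complete intersection domain $R=k[[s,v,y,z]]/(f_1,f_2,f_3)$ and an integer $m_*>0$ such that $H_R(m)$ is constant for $m\ge m_*$, while $\Delta H_R(m)<0$ for more than $(1-\varepsilon)m_*$ values of $m$.*

**Theorem C.** *Put*
$$(b_1,\dots,b_5)=(1221,1223,1341,60,61),\qquad(\alpha_1,\dots,\alpha_5)=(1221,1223,1341,59,60).$$
*For a positive multiple $\lambda$ of $1341!$, put $a_i=\lambda\alpha_i+1$ and $E=a_1\cdots a_5$. Over any field, the ring $R_\lambda$ of the numerical semigroup*
$$\langle E,\ Eb_1/a_1,\ \dots,\ Eb_5/a_5\rangle$$
*is a complete intersection of embedding dimension six. As $\lambda\to\infty$,*
$$\Delta H_{R_\lambda}(m)=-3540\lambda^3+O(\lambda^2)$$
*uniformly for $42000\lambda\le m\le47000\lambda$.*

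Theorem A has a consequence in every positive dimension.

**Corollary D.** *Let $k$ be infinite, $d\ge1$ and $c\ge3$. Every finite sequence of integers is a block of consecutive coefficients of $h_R(T)$ for some complete intersection $R$ over $k$ of dimension $d$ and embedding dimension $d+c$, with an isolated singularity. For $d\ge2$ these rings are normal domains.*

We do not settle monotonicity for numerical semigroups with four or five generators, or monotonicity of $H_R$ itself for complete intersections of dimension at least two.

### Method

Adjoining roots preserves the complete intersection property and turns a weighted filtration into the filtration by powers of the maximal ideal. We use this to convert polynomial interpolation on a finite subscheme of $\mathbb A^3$ into the Hilbert function of a complete intersection curve.

Trading weights for roots is akin to the step-by-step homogenization of McCullough and Peeva [MP]. Point configurations also underlie the Cohen–Macaulay examples of [O, GR]. Our interpolation argument is an elementary instance of the Castelnuovo–Horace method [Hi].

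Throughout, $[a]=1+T+\dots+T^{a-1}$ and $x_+=\max(x,0)$. We use the following obvious *truncation principle*. If two ideals of a local ring $(Q,\mathfrak n)$ agree modulo $\mathfrak n^K$, then the Hilbert functions of their quotients agree in degrees below $K$.

## 2. From interpolation to Hilbert functions

**Lemma 1.** *Let $A$ be a complete local $k$-algebra with residue field $k$ and maximal ideal $(x_1,\dots,x_p)$. Let $g_1,\dots,g_r$ be nonunits and let $a_1,\dots,a_r\ge1$. For $m\in\mathbb Z$, let $F_m\subseteq A$ be the ideal generated by the products $x^\beta g^\gamma$ with $|\beta|+\sum a_i\gamma_i\ge m$. Then $R=A[y_1,\dots,y_r]/(y_i^{a_i}-g_i)$ satisfies*
$$HS_R(T)=[a_1]\cdots[a_r]\sum_{m\ge0}\dim_k(F_m/F_{m+1})\,T^m .$$

*Proof.* The ring $R$ is local with maximal ideal $\mathfrak m=(x,y)$. It is free over $A$ on the monomials $y^\epsilon$ with $0\le\epsilon_i<a_i$. The ideal $\mathfrak m^m$ is spanned over $A$ by the monomials in $x,y$ of degree at least $m$. Dividing the exponent of each $y_i$ by $a_i$ with remainder gives
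$$\mathfrak m^m=\bigoplus_\epsilon F_{m-|\epsilon|}\,y^\epsilon .$$
The formula follows. ∎

Now fix a monic polynomial $p\in k[u]$ of degree $N\ge2$, polynomials $f,g\in k[u]$, and integers $a,b\ge4$ with $a\ge2\deg f$ and $b\ge2\deg g$. Define
$$R=\frac{k[[s,v,y,z]]}{\big(s^{2N}p(v/s^2),\ \ y^a-s^af(v/s^2),\ \ z^b-s^bg(v/s^2)\big)}.\tag{2}$$
The three equations are polynomials of order at least two. They are homogeneous when $v$ has weight two and $s,y,z$ have weight one. The ring $R$ is free of rank $Nab$ over $k[[s]]$. Hence it is a one-dimensional complete intersection of embedding dimension four.

Put $B=k[u]/(p)$, and map $k[u,Y,Z]$ to $B$ by $Y\mapsto f$, $Z\mapsto g$. For a subspace $V\subseteq k[u,Y,Z]$, let $\overline V$ be its image and put $\operatorname{def}V=N-\dim\overline V$. For $e\ge1$ and $m\ge0$, set
$$V_e(m)=\big\langle u^iY^\alpha Z^\beta:\ i<e,\ \ 2i+a\alpha+b\beta<m+e\big\rangle,\qquad \Phi(m)=\sum_{e\ge1}\operatorname{def}V_e(m).$$
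The terms with $e\ge2N$ vanish, because then $V_e(m)$ contains $1,u,\dots,u^{N-1}$.

**Proposition 2.** *For $m\ge a+b$, the ring (2) satisfies*
$$\Delta H_R(m-1)=\Phi(m)-\Phi(m-a)-\Phi(m-b)+\Phi(m-a-b).\tag{3}$$
*If $\Phi(m)=0$ for all $m\ge m_0$, then $H_R(m)=Nab$ for all $m\ge m_0+a+b-2$.*

*Proof.* The ring $A=k[[s,v]]/(s^{2N}p(v/s^2))$ has $k[[s]]$-basis $1,v,\dots,v^{N-1}$. It therefore embeds in $B[[s]]$ by $v\mapsto us^2$. Apply Lemma 1 to the elements $s^af$ and $s^bg$ of $A$.

As a $k[[s]]$-module, $F_m$ is generated by the elements
$$s^jv^i(s^af)^\alpha(s^bg)^\beta=s^{j+2i+a\alpha+b\beta}\,u^if^\alpha g^\beta$$
with $j+i+a\alpha+b\beta\ge m$. Write the exponent of $s$ on the right as $m+e-1$. The last inequality becomes $i<e$, and the condition $j\ge0$ becomes $2i+a\alpha+b\beta<m+e$. Thus, for $m\ge0$,
$$F_m=\prod_{e\ge1}s^{m+e-1}\,\overline{V_e(m)},\qquad \dim_k B[[s]]/F_m=Nm+\Phi(m).$$
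Since $F_0=A$, we get $\dim_kA/F_m=Nm+\Phi(m)-\Phi(0)$. Lemma 1 gives
$$T(1-T)HS_R(T)=(1-T^a)(1-T^b)\sum_{m\ge0}\dim_k(A/F_m)\,T^m .$$
Comparing coefficients proves (3).

Under the last hypothesis, $\dim_k F_m/F_{m+1}=N$ for $m\ge m_0$. The final assertion then follows from Lemma 1. ∎

## 3. The explicit counterexample

The ring (1) is the case
$$p=\prod_{i=1}^{28}(u-i),\qquad f=u^2,\qquad g=u^{14},\qquad a=b=28.$$
By Descartes' rule of signs, a nonzero real polynomial with at most $28$ terms has at most $27$ positive roots. So any $28$ distinct powers of $u$ form a basis of $B$.

Let $m\ge113$. For $e\ge2$, the space $V_e(m)$ contains the $30$ monomials with $i\le1$ and $\alpha+\beta\le4$. These map to distinct powers $u^{i+2\alpha+14\beta}$, so $\operatorname{def}V_e(m)=0$.

The space $V_1(m)$ consists of the polynomials in $Y,Z$ of degree at most $\lfloor m/28\rfloor$. The $28$ exponents $2\alpha+14\beta$ with $\alpha+\beta\le6$ are distinct. Therefore
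$$\Phi(m)=\begin{cases}28-15=13,&113\le m\le139,\\ 28-21=7,&140\le m\le167,\\ 0,&m\ge168.\end{cases}$$

By Proposition 2, $\Delta H_R(m)=-1$ for $168\le m\le194$, and $\Delta H_R(m)=7$ for $195\le m\le222$. Also $H_R(222)=28^3=21952$. Hence
$$H_R(167)=21783>H_R(168)=21782>\dots>H_R(194)=21756 .$$
This disproves the conjecture.

## 4. Proof of Theorem A

We take $B$ to be the ring of functions on a finite subset of $\mathbb A^3$. General points will contribute a negative constant to (3). Points on suitable planes will contribute tent-shaped functions, which we combine to obtain the prescribed sequence.

### Step 1. Decomposition into tents

All functions of $t$ are considered on $\{1,\dots,\ell\}$. For integers $e\ge1$ and $\rho$, put
$$q_e(t)=\Big\lceil\frac{t+e}2\Big\rceil,\qquad \theta_{e,\rho}(t)=\big(e-|q_e(t)-\rho|\big)_+ .$$
Call $\theta_{e,\rho}$ a *tent of height $e$*.

**Lemma 3.** *There are integers $e_1>\dots>e_r>J\ge\ell$ and $\rho_1,\dots,\rho_r$ such that*
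$$c_t=-\binom{J+1}2+\sum_{\nu=1}^r\theta_{e_\nu,\rho_\nu}(t)\qquad(1\le t\le\ell).$$

*Proof.* For $1\le j\le\ell$, let $x_j(t)=\lceil(t-j+1)/2\rceil$, so that $|x_j|\le\ell$. The function $(x_j)_+$ vanishes for $t<j$ and equals $1$ at $t=j$. Hence the $(x_j)_+$ form a $\mathbb Z$-basis of the integer-valued functions of $t$.

Suppose $e>\ell$ and $e\equiv j-1\pmod2$. Then $q_e-x_j$ is constant. So $(e-|x_j-\sigma|)_+$ is a tent of height $e$ for every integer $\sigma$. The choices $\sigma=e,-e,0$ give the tents
$$(x_j)_+,\qquad(-x_j)_+,\qquad e-|x_j|.$$
Moreover,
$$-(x_j)_+=(-x_j)_++(e-|x_j|)-e .$$

Expand $t\mapsto c_t$ as a sum of terms $\pm(x_j)_+$ and apply these identities. We obtain a number $r_0$, independent of $J$, with the following property. For every $J\ge\ell$, there is an integer $C$ with $0\le C\le r_0(J+2r_0)$ such that $c_t+C$ is a sum of $r_0$ tents with distinct heights in $(J,J+2r_0]$.

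Choose $J$ so large that $D=\binom{J+1}2-C\ge\ell$. Since $1\le x_1\le\ell$, both $x_1$ and $D-x_1$ are tents of any sufficiently large even height $e$. For the second, take $\sigma=D-e$. Add these two tents, with new and distinct heights. The total is $c_t+C+D=c_t+\binom{J+1}2$. ∎

### Step 2. The configuration of points

Fix the data of Lemma 3. For an integer $n_0\ge r+3$, put
$$N_0=J\binom{n_0+2}2,\qquad N_\nu=e_\nu(n_0-\nu)+\rho_\nu\quad(1\le\nu\le r),\qquad N=\sum_{\nu=0}^rN_\nu.$$
Comparing leading terms, we can choose $n_0$ so large that for all $n\in\{n_0-2,n_0-1,n_0\}$ and $1\le\nu\le r$,
$$N_0\le(J+1)\binom{n-r+1}2,\tag{4}$$
$$(e_\nu-1)(n-\nu+2)\le N_\nu\le(e_\nu+1)(n-\nu+1).\tag{5}$$
In particular every $N_\nu$ is positive, and $e_1<2N$.

Let $P_n$ be the space of polynomials in $Y,Z$ of degree at most $n$, with $P_{-1}=0$. Given $t$ and $e$, put $q=\min(e,q_e(t))$ and
$$W_e(n)=\bigoplus_{0\le i<q}u^iP_n\ \oplus\bigoplus_{q\le i<e}u^iP_{n-1}.$$
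We suppress the dependence on $t$. Then
$$\dim W_e(n)=e\binom{n+1}2+q(n+1).\tag{6}$$
Restriction of $W_e(n)$ to a plane $Y=\eta$ has rank $en+q$ and kernel $(Y-\eta)W_e(n-1)$.

Choose distinct nonzero $\eta_1,\dots,\eta_r\in k$. Let $\Pi_0=\mathbb A^3$, with coordinates $u,Y,Z$, and let $\Pi_\nu$ be the plane $Y=\eta_\nu$ for $\nu\ge1$. For $0\le\nu\le r$, choose a set $\Gamma_\nu\subset\Pi_\nu(k)$ of $N_\nu$ points so that:

1. The $N$ points have distinct $u$-coordinates and nonzero $Y$- and $Z$-coordinates.
2. The set $\Gamma_0$ avoids $\Pi_1,\dots,\Pi_r$.
3. For each space $W=W_e(n)$ with $e<2N$, $0\le n\le n_0$ and $1\le t\le\ell$, evaluation on $\Gamma_\nu$ has rank $\min(N_\nu,\dim W|_{\Pi_\nu})$.

These are finitely many nonempty open conditions on an affine space. For the third, nonemptiness follows by choosing the points one at a time, each raising the rank for as long as possible. Since $k$ is infinite, all the conditions can be met together.

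Let $\Gamma=\bigcup\Gamma_\nu$ and $p=\prod_{P\in\Gamma}(u-u(P))$. Let $f,g$ be the polynomials of degree less than $N$ that interpolate $Y,Z$ on $\Gamma$. Then $k[u,Y,Z]\to B=k^\Gamma$ is evaluation on $\Gamma$.

Choose $M\ge2N+\ell$ invertible in $k$, and let $R$ be the ring (2) with $a=b=M$. Since $f,g$ are units of $B$, the ring $R[1/s]$ is étale over $k((s))$. Hence its subring $R$ is reduced.

For $e<2N$, the inequality defining $V_e(nM+t)$ reads
$$M(\alpha+\beta-n)<t+e-2i.$$
Here $|t+e-2i|<M$ for $0\le i<e$. So the inequality says $\alpha+\beta\le n$ if $i<q_e(t)$, and $\alpha+\beta\le n-1$ otherwise. That is, $V_e(nM+t)=W_e(n)$. Formula (3) becomes
$$\Delta H_R(n_0M+t-1)=\sum_{e=1}^{2N-1}\Big(\operatorname{def}W_e(n_0)-2\operatorname{def}W_e(n_0-1)+\operatorname{def}W_e(n_0-2)\Big).\tag{7}$$

### Step 3. Computing the defects

Fix $t$, and let $n\in\{n_0-2,n_0-1,n_0\}$.

**The case $e\le J$.** Here $\dim W_e(n)\le N_0$, so evaluation on $\Gamma_0$ is injective. Thus $\operatorname{def}W_e(n)=N-\dim W_e(n)$. By (6), this $e$ contributes $-e$ to (7).

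**The case $e>J$.** For $1\le\nu\le r$, put $d_\nu=N_\nu-e(n-\nu+1)-q$. We claim that
$$\operatorname{def}W_e(n)=\sum_{\nu=1}^r(d_\nu)_+ .\tag{8}$$

By (5), $d_\nu\ge0$ when $e<e_\nu$, and $d_\nu\le0$ when $e>e_\nu$. The $e_\nu$ strictly decrease, so there is $0\le\kappa\le r$ with $d_\nu\ge0$ for $\nu\le\kappa$ and $d_\nu\le0$ for $\nu>\kappa$.

Filter $W^0=W_e(n)$ by the subspaces
$$W^\nu=(Y-\eta_1)\cdots(Y-\eta_\nu)\,W_e(n-\nu).$$
The space $W^\nu$ vanishes on $\Gamma_1,\dots,\Gamma_\nu$, and $\dim W^{\nu-1}/W^\nu=N_\nu-d_\nu$. By condition 3, evaluation $W^{\nu-1}/W^\nu\to k^{\Gamma_\nu}$ is injective for $\nu\le\kappa$ and surjective for $\nu>\kappa$. By (4), (6) and conditions 2 and 3, evaluation $W^r\to k^{\Gamma_0}$ is surjective.

The injectivity statements show that evaluation of $W^0$ on $\Gamma_1\cup\dots\cup\Gamma_\kappa$ has kernel $W^\kappa$. Its cokernel therefore has dimension $\sum_{\nu\le\kappa}d_\nu$. The surjectivity statements show that elements of $W^\kappa$ take arbitrary values on the remaining points: prescribe the values successively on $\Gamma_{\kappa+1},\dots,\Gamma_r,\Gamma_0$. This proves (8).

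Now consider the contribution of $(d_\nu)_+$ to (7).

- If $e>e_\nu$, it is zero at all three values of $n$.
- If $e<e_\nu$, it equals the affine function $d_\nu$ at all three values, so its second difference is zero.
- If $e=e_\nu$, then $q=q_e(t)$ because $t\le\ell<e$. Put $x=\rho_\nu-q_e(t)$. The contribution is
$$(x-e)_+-2x_++(x+e)_+=(e-|x|)_+=\theta_{e_\nu,\rho_\nu}(t).$$

Adding all contributions and using Lemma 3 gives
$$\Delta H_R(n_0M+t-1)=-\binom{J+1}2+\sum_{\nu=1}^r\theta_{e_\nu,\rho_\nu}(t)=c_t .$$
This proves Theorem A, with $m=n_0M-1$. ∎

### Proof of Corollary D

In dimension one, the coefficients of $h_R$ are the numbers $\Delta H_R(m)$. Adjoining a power series variable leaves $h_R$ unchanged. Adjoining a variable with square zero multiplies $h_R$ by $1+T$, and every block $(c_t)$ has the form $(c'_{t-1}+c'_t)$ for suitable integers $c'_0,\dots,c'_\ell$. So Theorem A gives a complete intersection with the desired block, defined by $c$ polynomials of order at least two in $n=d+c$ variables.

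Choose $K\ge2$ beyond the position of the block. Add to each equation a general linear combination of the monomials of degrees $K$ and $K+1$.

At any geometric point other than the origin, these monomials realize all first-order jets: if $x_i\ne0$ there, use $x_i^K$ and the $x_i^Kx_j$. The condition that the equations vanish at that point with Jacobian rank less than $c$ thus has codimension $c+(n-c+1)>n$ in the space of perturbations. A general perturbation therefore defines a scheme that is smooth of dimension $d$ away from the origin.

Its completed local ring at the origin is a complete intersection with an isolated singularity. By truncation, the block is unchanged. Normality for $d\ge2$ follows from Serre's criterion. ∎

## 5. Proof of Theorem B

Write $\pi_n=\binom{n+2}2$. For a large integer $L$, put $N=\pi_L$. Let $R$ be the ring (2) with
$$p=u^N,\qquad f=(1+u)^N-1,\qquad g=(1+u)^{N^2}-1,\qquad a=M,\qquad b=M+1,$$
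where $M\ge2N^2$. We compute its Hilbert function and then perturb it to a domain.

**The defects.** Let $U(e,n)=\bigoplus_{i<e}u^iP_n$. Its image in $B$ is spanned by the powers $(1+u)^{i+N\alpha+N^2\beta}$ with $i<e$ and $\alpha+\beta\le n$. For $e\le N$ and $n\le L$, these exponents are distinct.

In characteristic zero, any $N$ distinct powers $(1+u)^{m_i}$ form a basis of $k[u]/(u^N)$. Indeed, the determinant of the matrix $\big(\binom{m_i}{j}\big)_{0\le i,j<N}$ is a nonzero multiple of a Vandermonde determinant. Therefore
$$\operatorname{def}U(e,n)=(N-e\pi_n)_+\qquad(e\ge1,\ 0\le n\le L),$$
where both sides vanish if $e\ge N$.

For $m\ge Lb$, every $V_e(m)$ contains $U(1,L)$, so $\Phi(m)=0$. By Proposition 2,
$$H_R(m)=Nab\qquad\text{for }m\ge m_*:=(L+2)(M+1).$$

**The descents.** If $e<2N$, $0\le n\le L$ and $3N\le t\le M-2N$, then the defining inequalities give $V_e(nM+t)=U(e,n)$. Put $\phi(n)=\sum_{e\ge1}(N-e\pi_n)_+$. By (3),
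$$\Delta H_R(nM+t-1)=\phi(n)-2\phi(n-1)+\phi(n-2)\tag{9}$$
for $2\le n\le L$ and $3N<t\le M-2N$.

Call such an $n$ *exceptional* if $e\pi_{n-2}<N<e\pi_n$ for some $e\ge1$. If $n$ is not exceptional, each $e$ with $e\pi_n\le N$ contributes $-e$ to (9), and every other $e$ contributes zero. Since $\pi_n\le N$, the value (9) is then negative.

Each $e$ makes at most two values of $n$ exceptional. If $n\ge L^{2/3}$ is exceptional, the corresponding $e$ is less than $N/\pi_{n-2}=O(L^{2/3})$. So there are $O(L^{2/3})$ exceptional values in all. The number of $m$ with $\Delta H_R(m)<0$ is therefore at least
$$\big(L-O(L^{2/3})\big)(M-5N).$$
For large $L$, this exceeds $(1-\varepsilon)m_*$.

**Passing to a domain.** Choose $K>m_*$ with $K\equiv2N+1\pmod{Nab}$. Define $R'$ by replacing the equation $v^N$ of $R$ with $v^N-s^K$. By truncation, $H_{R'}(m)=H_R(m)$ for $m\le m_*$.

The ring $R'$ is free of rank $Nab$ over $k[[s]]$. So its maximal ideal satisfies $\dim_k\mathfrak m^m/s\mathfrak m^m=Nab$ for all $m$. The equality $H_{R'}(m_*)=Nab$ forces $\mathfrak m^{m_*+1}=s\mathfrak m^{m_*}$. Hence $H_{R'}(m)=Nab$ for all $m\ge m_*$, and $H_{R'}=H_R$.

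Finally, $R'$ is free of rank $ab$ over
$$A'=k[[s,v]]/(v^N-s^K)=k[[\tau^N,\tau^K]].$$
Both $f$ and $g$ have a simple zero at $0$. Thus $s^af(v/s^2)$ has $\tau$-order $Na+K-2N\equiv1\pmod a$. Likewise $s^bg(v/s^2)$ has $\tau$-order congruent to $1$ modulo $b$.

Every residue field of the $ab$-dimensional algebra $R'\otimes_{A'}k((\tau))$ therefore has ramification index over $k((\tau))$ divisible by both $a$ and $b$. As $a$ and $b$ are coprime, that algebra is a field. Its subring $R'$ is a domain. ∎

## 6. Proof of Theorem C

**The ring.** Every prime factor of $a_i$ exceeds $1341$. A common prime factor of $a_i$ and $a_j$ would divide $\alpha_i-\alpha_j$. Hence the $a_i$ are pairwise coprime, and $\gcd(a_i,b_i)=1$. Consider
$$R=k[[x,y_1,\dots,y_5]]/(y_i^{a_i}-x^{b_i}:1\le i\le5).$$
Map $R$ to $k[[\tau]]$ by $x\mapsto\tau^E$ and $y_i\mapsto\tau^{Eb_i/a_i}$. By the Chinese remainder theorem, the $k[[x]]$-basis $\{y^\epsilon:0\le\epsilon_i<a_i\}$ maps to powers of $\tau$ whose exponents represent each class modulo $E$ once. So the map is injective and identifies $R$ with $R_\lambda$. The equations have order at least two, so $R_\lambda$ is a complete intersection of embedding dimension six.

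For $n\ge0$, consider all expressions $n=\gamma_0+\sum_{i=1}^5\gamma_ib_i$ with $\gamma_i\in\mathbb N$. Define
$$o(n)=\max\Big(\gamma_0+\sum\gamma_ia_i\Big),\qquad \omega(n)=\max\sum\gamma_i\alpha_i=n-\min(\gamma_0+\gamma_4+\gamma_5).$$
Then $0\le o(n)-\lambda\omega(n)\le n$. In Lemma 1 with $A=k[[x]]$, we have $x^n\in F_m$ exactly when $o(n)\ge m$. Hence
$$(1-T)HS_R(T)=\frac{\prod_{i=1}^5(1-T^{a_i})}{(1-T)^4}\sum_{n\ge0}T^{o(n)}.\tag{10}$$

Let $S=\langle1221,1223,1341\rangle$. Note that $\omega(n)=n$ exactly when $n\in S$.

**Claim 1.** *If $n\ge31\cdot1221=37851$, then $\omega(n)\ge n-1$.*

Write the least nonnegative residue of $n$ modulo $1221$ as $i+60j$, with $0\le i\le59$ and $0\le j\le20$. If $i\ge40$, then $j\le19$, and we replace $(i,j)$ by $(i-39,j+21)$, which adds $1221$. In all cases we obtain $i,j\ge0$ with
$$i+j\le60,\qquad i+60j<2\cdot1221,\qquad i+60j\equiv n\pmod{1221}.$$
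Put $n'=1221(\lfloor i/2\rfloor+\lfloor j/2\rfloor)+i+60j$. Then
$$n'=1223\lfloor i/2\rfloor+1341\lfloor j/2\rfloor+\beta\qquad\text{with }\beta\in\{0,1,60,61\}.$$
Since $n'<32\cdot1221$, the difference $n-n'$ is a nonnegative multiple of $1221$. Thus $n\in S+\beta$, which proves the claim.

**Claim 2.** *An integer $n<39\cdot1221=47619$ has at most one expression in the three generators of $S$.*

Such an expression has at most $38$ summands. Given two expressions, let $i$ and $j$ be the differences of their coefficients of $1223$ and $1341$. Then $|i|,|j|,|i+j|\le38$, and $1221$ divides $2(i+60j)$. Hence $i+60j\in\{0,\pm1221\}$. The values $\pm1221$ force $(i,j)=\pm(21,20)$, contradicting $|i+j|\le38$. The value $0$ forces $i=j=0$. This proves the claim.

**The leading term.** Put $\Omega(T)=\sum_nT^{\omega(n)}$, and let $\sigma$ be the indicator function of $S$. By Claim 1, the coefficient of $T^j$ in $\Omega$ is $\sigma(j)+1-\sigma(j+1)$ for $j\ge37851$. By Claim 2, $\Omega$ therefore agrees in degrees $37851$ through $47617$ with
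$$\frac1{1-T}-\frac{1-T}{T(1-T^{1221})(1-T^{1223})(1-T^{1341})}.$$

Multiply both series by $(1-T)\prod_i[\alpha_i]$, a polynomial of degree $3900$. We find that
$$D(T)=\frac{\prod_{i=1}^5(1-T^{\alpha_i})}{(1-T)^4}\,\Omega(T)$$
agrees in degrees $41751$ through $47617$ with
$$\prod_i[\alpha_i]-\frac{[59][60]}{T(1-T)}.$$
All coefficients of $D$ in that range are thus equal to $-59\cdot60=-3540$.

Now consider
$$D(T^\lambda)\,[\lambda]^4=\frac{\prod_{i=1}^5(1-T^{\lambda\alpha_i})}{(1-T)^4}\sum_{n\ge0}T^{\lambda\omega(n)}.\tag{11}$$
The polynomial $[\lambda]^4$ has degree less than $4\lambda$. Its coefficients in each residue class of degrees modulo $\lambda$ sum to $\lambda^3$. So for $42000\lambda\le m\le47000\lambda$, the coefficient of $T^m$ in (11) is $-3540\lambda^3$.

**The error.** Expand (10) and (11) as signed sums of terms $T^j/(1-T)^4$, indexed by $n$ and a subset of $\{1,\dots,5\}$. By Claim 1, only $n\le47001$ contributes in degrees $m\le47000\lambda$. For these $n$, corresponding exponents $j$ in the two expansions differ by at most $47006$.

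Changing $j\ge0$ by one changes the coefficient of $T^m$ by at most $\binom{m+2}2=O(\lambda^2)$. The number of terms is bounded independently of $\lambda$. So the coefficients of $T^m$ in (10) and (11) differ by $O(\lambda^2)$, uniformly in the stated range. This proves Theorem C. ∎
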